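\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\IR}{\mathbb R}
\newcommand{\IP}{\mathbb P}
\newcommand{\IE}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\erf}{erf}
\newcommand{\dettwo}{{\det}_2}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remarks}[Theorem]{Remarks}

\begin{document}
\title{The $N$-particle law in the Vlasov--Poisson limit\\ and the exact size of chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}
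\maketitle

\begin{abstract}
\noindent We determine the joint law of all $N$ particles, up to an error that vanishes in total variation, for deterministic three-dimensional systems with Coulomb or Newton forces in the mean field scaling. The initial data are independent, the time interval is arbitrary, and the force is cut off at distance $N^{-\delta}$ with $\frac14<\delta<\frac49$. The law is the product of the Vlasov--Poisson solution, tilted by explicit pair correlations. This gives an asymptotic formula for the relative entropy of every marginal. Unless the mean field focuses characteristics perfectly, entropy is produced at Landau's rate, including the Coulomb logarithm, and $n$ particles are asymptotically independent if and only if $n=o(N/\sqrt{\log N})$.
\end{abstract}

\section{Introduction}
A large system of charges or point masses is described, to leading order, by the Vlasov--Poisson equation
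\begin{equation}\label{VP}
\partial_t f+p\cdot\nabla_q f+E_t\cdot\nabla_p f=0,\qquad E_t=k*\rho_t,\qquad \rho_t=\int f_t\,\dd p,
\end{equation}
where $k(q)=\sigma q/|q|^3$ on $\IR^3$. The sign is $\sigma=+1$ for electrostatic and $\sigma=-1$ for gravitational forces.

The assumption behind \eqref{VP} is that particles which start independently stay independent. This can only be approximately true. Physical kinetic theory predicts that the dynamics creates pair correlations, that higher correlations are negligible, and that the pair correlations produce entropy at the rate found by Landau. A mean field limit confirms independence for a limited number of particles. Here we ask for the law $F^N_t$ of all $N$ particles.

We show that $F^N_t$ is asymptotically equal to $f_t^{\otimes N}$ times the exponential of an explicit sum over pairs. The relative entropy of the $n$-particle marginal with respect to $f_t^{\otimes n}$ turns out to be
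\[
\tfrac12\tr\Bigl[\tfrac nN\Gamma_t-\log\bigl(1+\tfrac nN\Gamma_t\bigr)\Bigr]+o(1),\qquad 1\le n\le N,
\]
where $\Gamma_t$ is the pair correlation of the linearized Vlasov equation. Landau's entropy production and the exact number of particles that remain independent both follow from this formula.

We do not remove the cut-off. The mean field limit for point particles on arbitrary time intervals is not proved here.

\subsection{Previous results}
For Lipschitz forces the mean field limit goes back to Braun and Hepp, 1977 \cite{BH} and Dobrushin, 1979 \cite{Dob}. Hauray and Jabin \cite{HJ} and Boers and Pickl \cite{BP} treated singularities weaker than Coulomb's. Lazarovici and Pickl \cite{LP} reached the Coulomb force, with a cut-off $N^{-\delta}$, $\delta<\frac13$. The range was extended to $\delta<\frac7{18}$ by Gra{\ss} \cite{Grass} and to $\delta<\frac5{12}$ by Feistl-Held and Pickl \cite{FP}. These Coulomb results hold on arbitrary time intervals and compare trajectories with characteristics.

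Without cut-off, Bresch, Duerinckx and Jabin \cite{BDJ} treated locally square integrable forces, and Duerinckx and Jabin \cite{DJ} the planar Coulomb force. Very recently, He and Lin \cite{HL1,HL2} proved the limit for the three-dimensional force without cut-off, on a short time interval depending on the data. Their estimates give independence in total variation for up to $N^{1/2-\epsilon}$ particles.

Finer information is available for more regular systems. For bounded forces the relative entropy of the $N$-particle law stays bounded, by Jabin and Wang \cite{JW}. For diffusions, Lacker \cite{Lacker} found the order $(n/N)^2$ for the entropy of the marginals. The size of correlations was studied by Paul, Pulvirenti and Simonella \cite{PPS} and by Duerinckx \cite{Due}. Collisional corrections for smooth potentials are the subject of \cite{BPS,Due,DSR}. Densities that are exponentials of pair sums arise for diffusions from Girsanov's formula, see Sznitman \cite{Szn}. The quantum counterpart of our first theorem is the norm approximation of bosonic states by Bogoliubov theory \cite{GMM,LNS}.

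To our knowledge, the $N$-particle law, its entropy and the size of chaos have not been determined before for deterministic particles with a Coulomb force and a vanishing cut-off. Our range of $\delta$ also goes beyond that of \cite{FP}, under stronger assumptions on the initial density.

\section{The microscopic model}
Fix $\frac14<\delta<\frac49$ and write $r=N^{-\delta}$. The regularized force is any smooth, odd function $k^N:\IR^3\to\IR^3$ with
\begin{equation}\label{cutoff}
k^N(q)=k(q)\ \text{ for }|q|\ge r,\qquad |\partial^\alpha k^N(q)|\le C_\alpha(|q|+r)^{-2-|\alpha|}\ \text{ for all }\alpha .
\end{equation}
By Newton's theorem, the convolution of $k$ with a radial mollifier of radius $r$ is an example. The particles $z_i=(q_i,p_i)$ obey
\begin{equation}\label{Newton}
\dot q_i=p_i,\qquad \dot p_i=\frac1N\sum_{j\ne i}k^N(q_i-q_j),\qquad i=1,\dots,N.
\end{equation}
This flow is global and preserves Lebesgue measure. The initial data have the law $\IP_0=f_0^{\otimes N}$, with expectation $\IE_0$. We denote by $F^N_t$ the density of $(z_1(t),\dots,z_N(t))$, by $F^{N,n}_t$ its $n$-particle marginal, and by $\mu^N_t=\frac1N\sum_i\delta_{z_i(t)}$ the empirical measure.

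Throughout, $T>0$ is arbitrary and $t\in[0,T]$. Constants $c,C>0$ may depend on $f_0$, $T$, $\delta$ and the constants in \eqref{cutoff}, but not on $N$, $n$ or $t$. In the proofs $N$ is large.

\section{The mean field solution}
We make the following assumption.
\begin{itemize}
\item[(A)] $f_0$ is a smooth positive probability density on $\IR^6$ which decays faster than any power, and all derivatives of $\log f_0$ of order at least one are bounded.
\end{itemize}
For instance, $\log f_0$ may be $-\sqrt{1+|z|^2}$ plus any smooth function that is bounded with all its derivatives, after normalization. No smallness or symmetry is required.

\begin{Lemma}\label{Lemma:reg}
Equation \eqref{VP} has a unique global solution with locally in time bounded density. Let $\varphi_t=(Q_t,P_t)$ be its characteristic flow, so that $f_t=f_0\circ\varphi_t^{-1}$. Uniformly on $[0,T]$, the functions $\rho_t,E_t$ are bounded with all derivatives, the derivatives of order at least one of $\varphi_t$, $\varphi_t^{-1}$ and $\log f_t$ are bounded, and $f_t$ decays faster than any power.
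\end{Lemma}

\begin{proof}
For bounded, rapidly decaying data, Lions and Perthame \cite{LionsPerthame} construct a solution with $\rho\in L^\infty([0,T]\times\IR^3)$. It is unique by Loeper \cite{Loeper}; see also \cite[Section 3]{LP}. The field is then bounded and log-Lipschitz. Hence the flow exists and transports $f_0$, the quantities $1+|\varphi_t(z)|$ and $1+|z|$ are comparable, and $\varphi_t^{-1}$ is uniformly H\"older continuous at distances below one. Thus $f_t$ decays rapidly and $\rho_t\in C^{0,\gamma}$ for some $\gamma\in(0,1)$.

If $\rho_t\in C^{j,\gamma}$, the Schauder estimates give $E_t\in C^{j+1,\gamma}$, so $D\varphi_t^{\pm1}\in C^{j,\gamma}$. Since $|\partial^\alpha f_0|\le C_\alpha f_0$, it follows that $\rho_t\in C^{j+1,\gamma}$. We conclude by induction.
\end{proof}

\subsection{Characteristic coordinates}
We describe the particles by $y_i(t)=\varphi_t^{-1}(z_i(t))$ and write $Y=(y_1,\dots,y_N)$. In these coordinates the mean field distribution is the fixed measure $\nu=f_0(y)\,\dd y$, and \eqref{Newton} reads
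\begin{equation}\label{ydot}
\dot y_i=\frac1N\sum_{j\ne i}B_t(y_i,y_j)+b_t(y_i).
\end{equation}
Here, with $J_t=(D_p\varphi_t^{-1})\circ\varphi_t$ and $E^N_t=k^N*\rho_t$,
\begin{align*}
B_t(y,y')&=J_t(y)\bigl[k^N(Q_t(y)-Q_t(y'))-E^N_t(Q_t(y))\bigr],\\
b_t(y)&=J_t(y)\bigl[(1-\tfrac1N)E^N_t-E_t\bigr](Q_t(y)).
\end{align*}
Both fields are divergence free in $y$, being pull-backs of divergence free fields under a volume preserving map. Moreover $\int B_t(y,y')\,\nu(\dd y')=0$. Put
\[
h_t(y,y')=\nabla\log f_0(y)\cdot B_t(y,y'),\qquad \beta_t=\nabla\log f_0\cdot b_t .
\]
For $w$ bounded with bounded gradient, integration by parts gives
\begin{equation}\label{ibp}
\int B_t(\cdot,y')\cdot\nabla w\,\dd\nu=-\int h_t(\cdot,y')\,w\,\dd\nu,\qquad \int b_t\cdot\nabla w\,\dd\nu=-\int\beta_t\,w\,\dd\nu .
\end{equation}
A function of several variables is called \emph{canonical} if its $\nu$-integral in each single variable vanishes. Taking $w=1$ in \eqref{ibp}, we see that $h_t$ and $\beta_t$ are canonical.

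The function $k^N-k$ is odd, supported in $|q|\le r$ and bounded by $C|q|^{-2}$. So all derivatives of $E^N_t-E_t$ are $O(r^2)$. Since $N^{-1}\le r^2$, we obtain
\begin{equation}\label{Bbounds}
|\partial^\alpha b_t|+|\partial^\alpha\beta_t|\le C_\alpha r^2,\qquad r^{|\alpha|}\bigl(|\partial^\alpha B_t|+|\partial^\alpha h_t|\bigr)\le C_\alpha A_t,
\end{equation}
where
\[
A_t(y,y')=1+\bigl(|Q_t(y)-Q_t(y')|+r\bigr)^{-2}.
\]

\subsection{The pair correlation}
We identify functions of two variables with integral operators on $L^2(\nu)$, and write $\|\cdot\|$ for the operator norm. In the linearized equation
\[
\partial_t\tilde f+p\cdot\nabla_q\tilde f+E_t\cdot\nabla_p\tilde f+\Bigl(k^N*\int\tilde f_t\,\dd p\Bigr)\cdot\nabla_pf_t=0,\qquad \int\tilde f_t=0,
\]
substitute $\tilde f_t=f_t\cdot(\phi_t\circ\varphi_t^{-1})$. The result is $\partial_t\phi_t=-h_t\phi_t$. Let $V_t$ be its propagator, so $\dot V_t=-h_tV_t$ and $V_0=1$. The \emph{pair correlation} is
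\[
\Gamma_t=V_tV_t^*-1 .
\]
Thus $1+\Gamma_t$ is the covariance that the linearized flow produces from white noise. With $\bar h_t=h_t+h_t^*$,
\begin{equation}\label{Gammadot}
\dot\Gamma_t=-\bar h_t-h_t\Gamma_t-\Gamma_th_t^*,\qquad \Gamma_0=0 .
\end{equation}
Since $\rho_t$ is bounded, $\sup_y\int A_t(y,\cdot)\,\dd\nu\le C$, and Schur's test gives $\|h_t\|\le C$. Hence
\begin{equation}\label{spectrum}
c\le 1+\Gamma_t\le C .
\end{equation}
We may therefore define
\[
g^a_t=\Gamma_t(1+a\Gamma_t)^{-1}\quad(0\le a\le1),\qquad g_t=g^1_t=1-(1+\Gamma_t)^{-1}.
\]
These operators depend on $N$ through $r$. By \eqref{Gammadot} and $g^a=\Gamma-a\Gamma(1+a\Gamma)^{-1}\Gamma$, they have bounded, continuous, symmetric and canonical kernels.

\section{Statement of the results}
We write $H(F|G)=\int F\log(F/G)$ for the relative entropy and $\TV\in[0,1]$ for the total variation distance. Pinsker's inequality says that $2\TV^2\le H$. For a symmetric Hilbert--Schmidt operator $w<1$ we put $\log\dettwo(1-w)=\tr[w+\log(1-w)]$.

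\begin{Definition}
Draw $y_1,\dots,y_N$ one after the other, the conditional law of $y_m$ being proportional to
\[
\exp\Bigl(\frac1N\sum_{i<m}g_t^{m/N}(y_m,y_i)\Bigr)\,\nu(\dd y_m).
\]
We denote by $G^N_t$ the law of $(\varphi_t(y_1),\dots,\varphi_t(y_N))$. We also set
\[
\Lambda_t(Y)=\frac1N\sum_{i<j}g_t(y_i,y_j)+\frac12\log\dettwo(1-g_t).
\]
\end{Definition}

\noindent In all results we assume (A), $\sigma=\pm1$ and $\frac14<\delta<\frac49$. The exponent $\kappa>0$ depends only on $\delta$.

\begin{Theorem}[The $N$-particle law]\label{Thm:law}
For every $T>0$,
\[
\sup_{t\le T}H(F^N_t|G^N_t)\le CN^{-\kappa}.
\]
Moreover, for every $D>0$ there are constants $L,C_D$ such that for all $t\le T$:
\begin{enumerate}[a)]
\item $F^N_t(\mathcal B)\le N^Lf_t^{\otimes N}(\mathcal B)+C_DN^{-D}$ for every Borel set $\mathcal B\subset\IR^{6N}$;
\item outside a set of $F^N_t$-measure at most $C_DN^{-D}$,
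\[
\Bigl|\log\frac{F^N_t(z_1,\dots,z_N)}{f_t(z_1)\cdots f_t(z_N)}-\Lambda_t\bigl(\varphi_t^{-1}(z_1),\dots,\varphi_t^{-1}(z_N)\bigr)\Bigr|\le N^{-\kappa}.
\]
\end{enumerate}
\end{Theorem}

\noindent Part a) transfers concentration estimates from independent samples to the interacting system. In particular it contains the mean field limit, here stated in the first Wasserstein distance.

\begin{Corollary}
For all $T,\epsilon,D>0$ there is a constant $C$ such that
\[
\IP_0\bigl[\exists t\le T:\ W_1(\mu^N_t,f_t)>N^{-1/6+\epsilon}\bigr]\le CN^{-D}.
\]
\end{Corollary}

\begin{proof}
Consider $N$ independent points whose law on $\IR^6$ has all moments finite. By Fournier and Guillin \cite{FG}, their empirical measure is within distance $\frac12N^{-1/6+\epsilon}$ of that law, except with a probability smaller than any power of $N$. The constants depend only on the moments. By a), the same holds for $\mu^N_t$ at each fixed $t$. On the event $\max_i|p_i(0)|\le N$, whose complement is also smaller than any power, $t\mapsto W_1(\mu^N_t,f_t)$ is $CN$-Lipschitz. Now take a union bound over a time grid of mesh $N^{-2}$.
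\end{proof}

\begin{Theorem}[Entropy of the marginals]\label{Thm:entropy}
Let $H_n(t)=H(F^{N,n}_t|f_t^{\otimes n})$. Uniformly in $1\le n\le N$ and $t\le T$,
\[
H_n(t)=\frac12\tr\Bigl[\frac nN\Gamma_t-\log\Bigl(1+\frac nN\Gamma_t\Bigr)\Bigr]+O(N^{-\kappa}),
\]
and the trace is at most $C(n/N)^2\log N$. In particular $\TV(F^{N,n}_t,f_t^{\otimes n})\to0$ whenever $n=o(N/\sqrt{\log N})$.
\end{Theorem}

\noindent To evaluate the trace we exclude one degenerate situation. Let $Q_{s',s}(q,p)$ be the position at time $s'$ of the characteristic that passes through $(q,p)$ at time $s$.

\begin{Definition}
The solution has \emph{no perfect focus} on $[0,t]$ if the set $\{p:\ Q_{s',s}(q,p)=q'\}$ has Lebesgue measure zero for all $s\ne s'$ in $[0,t]$ and all $q,q'$.
\end{Definition}

\noindent Conjugate points and caustics are allowed. Let $\mathcal S(f)=-\int f\log f$ be Boltzmann's entropy. Landau's entropy production is
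\[
\mathcal D(f)=\pi\iiint\frac{\bigl|\Pi_{p-p'}\bigl(\nabla_p\log f(q,p)-\nabla_p\log f(q,p')\bigr)\bigr|^2}{|p-p'|}\,f(q,p)f(q,p')\,\dd p\,\dd p'\,\dd q,
\]
where $\Pi_v$ is the orthogonal projection onto $v^\perp$.

\begin{Theorem}[Entropy production and the size of chaos]\label{Thm:Landau}
Let $t>0$ and suppose that there is no perfect focus on $[0,t]$. Then $\Sigma_t=\delta\int_0^t\mathcal D(f_s)\,\dd s$ is positive, and as $N\to\infty$:
\begin{enumerate}[a)]
\item $H_n(t)=(\Sigma_t+o(1))\,(n/N)^2\log N$, uniformly for $N^{1-\kappa/2}\le n\le N$;
\item $\mathcal S(F^{N,1}_t)-\mathcal S(f_0)=(\Sigma_t+o(1))\,\dfrac{\log N}N$;
\item if $n\sqrt{\log N}/N\to\lambda\in[0,\infty]$, then
\[
\TV(F^{N,n}_t,f_t^{\otimes n})\longrightarrow\erf\Bigl(\frac\lambda2\sqrt{\Sigma_t}\Bigr),\qquad \erf(x)=\frac2{\sqrt\pi}\int_0^xe^{-s^2}\dd s .
\]
\end{enumerate}
\end{Theorem}

\begin{Remarks}\mbox{}
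\begin{enumerate}[1)]
\item Part b) is an $H$-theorem for the reversible system \eqref{Newton}, at leading order on the Vlasov time scale. Its constant is the one predicted by the collision term
\[
\frac{2\pi\log(1/r)}N\,\nabla_p\cdot\int\frac{\Pi_{p-p'}}{|p-p'|}\bigl(f(q,p')\nabla_pf(q,p)-f(q,p)\nabla_pf(q,p')\bigr)\dd p' .
\]
\item There is no perfect focus, at any time, if $E_t$ is real analytic in $q$, locally uniformly in $t$. Indeed, $p\mapsto Q_{s',s}(q,p)$ is then analytic, and it is not constant because $E$ is bounded.
\item For all data satisfying (A), there is no perfect focus as long as $t^2\sup_{s\le t}\|\nabla E_s\|_\infty<\pi^2$. The difference $x$ of two characteristics obeys $|\ddot x|\le\|\nabla E\|_\infty|x|$. If $x\not\equiv0$ vanished twice, then $\int|\dot x|^2=-\int x\cdot\ddot x$ between the zeros would contradict Wirtinger's inequality.
\end{enumerate}
\end{Remarks}

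\section{The logarithmic density as a measure of chaos}\label{Section:strategy}
Let $e^{\ell_t}\nu^{\otimes N}$ be the law of $Y(t)$. By Liouville's theorem,
\[
\ell_t(Y(t))=\sum_i\bigl[\log f_0(y_i(0))-\log f_0(y_i(t))\bigr].
\]
Along every trajectory we therefore have
\begin{equation}\label{elldot}
\frac{\dd}{\dd t}\ell_t(Y(t))=-\frac1{2N}\sum_{i\ne j}\bar h_t(y_i,y_j)-\sum_i\beta_t(y_i).
\end{equation}
The right side is bounded by $CN^2$, and so is $\ell_t$. We never compare individual trajectories with characteristics. The proof has three steps.

\begin{enumerate}
\item We write the right side of \eqref{elldot} as a total time derivative plus a remainder that is small \emph{for independent particles}. This is a perturbed test function argument \cite{PSV}, carried to high order. The first term is $\Lambda_t$, and each further term gains a power of $N$.
\item We stop the dynamics when $\ell_t$ reaches $L\log N$. Before that time, the probability of an event exceeds its probability for independent particles by at most a factor $N^L$. So the remainder is small for the interacting system as well. Stopping a measure of chaos at a threshold follows \cite{BP,LP}, and the comparison with a product measure is in the spirit of \cite{Yau,JW}.
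\item We show that the threshold is not reached. The reason is the strict inequality $g_t\le1-c$, which gives $\Lambda_t$ an exponential tail of rate larger than one.
\end{enumerate}

\noindent For a function $X$ of $Y$, possibly constant, we write $X\prec\zeta$ or $X=O_\prec(\zeta)$ if
\[
\|X\|_{L^M(\nu^{\otimes N})}\le C_{M,\epsilon}N^\epsilon\zeta\qquad\text{for all }M<\infty,\ \epsilon>0 .
\]
A family of events is \emph{negligible} if its probability is $O(N^{-D})$ for every $D$. Both notions are uniform in $t$ and in indices such as $n$. By Markov's inequality, $X\prec\zeta$ implies that $\{|X|>N^\epsilon\zeta\}$ is negligible under $\nu^{\otimes N}$.

Two small parameters will appear:
\[
\theta=\frac1{\sqrt N\,r}=N^{\delta-1/2},\qquad d=N^{-1/9}\ge r .
\]
A pair is called slow if $|y-y'|$ is at most of order $d$. Because $\frac14<\delta<\frac49$, we can fix $\eta>0$ such that
\begin{equation}\label{eta}
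\theta,\qquad r,\qquad \sqrt N\,r^2,\qquad \frac{\theta^2}d=N^{2\delta-8/9},\qquad \frac{\theta d^{3/2}}{r^{1/2}}=N^{3\delta/2-2/3}
\end{equation}
are all at most $N^{-2\eta}$. The theorems will be proved with $\kappa=\eta/3$.

\section{Bounds on encounters}
For a symmetric function $A\ge0$ of two variables and $j\in\{1,2,\infty\}$, let $[A]_j=\sup_y\|A(y,\cdot)\|_{L^j(\nu)}$, with $[A]_\infty=\sup A$. Put $\bar A=\int_0^TA_t\,\dd t$. For a pair $y,y'$ we abbreviate $x(t)=Q_t(y)-Q_t(y')$.

\begin{Lemma}\label{Lemma:enc}\mbox{}
\begin{enumerate}[a)]
\item $\displaystyle\int_0^T\frac{\dd t}{(|x(t)|+R)^2}\le\frac C{R\,|y-y'|}$ for all $R>0$.
\item $[A_t]_1\le C$ and $[\bar A]_2^2\le C\log N$.
\item $[\bar A\one_{|y-y'|\ge d}]_\infty\le C/(rd)$ and $[A_t\one_{|y-y'|\le2d}]_2\le Cd^{3/2}r^{-1/2}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
a) Let $\Delta=|y-y'|$. By Lemma \ref{Lemma:reg}, $c\Delta\le|x|+|\dot x|\le C\Delta$ and $|\ddot x|\le C\Delta$. We claim that the set of times with $|x(t)|\le R$ has measure at most $CR/\Delta$. This is trivial if $R>c\Delta/2$. Otherwise, $|x(t_1)|\le R$ implies $|\dot x(t_1)|\ge c\Delta/2$. The component of $\dot x(t)$ in the direction of $\dot x(t_1)$ then stays above $c\Delta/4$ for $|t-t_1|\le t_0$, where $t_0>0$ is a constant. So each interval of length $t_0$ contributes at most $8R/(c\Delta)$, which proves the claim. Apply it with the radii $2^jR$ and sum over $j\ge0$.

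b) The first bound was noted above. For the second, order two times according to the size of $|x|$ and use a) with $R=|x(s)|+r$:
\[
\Bigl(\int_0^T\frac{\dd t}{(|x(t)|+r)^2}\Bigr)^2\le\frac C{|y-y'|}\int_0^T\frac{\dd s}{(|x(s)|+r)^3}.
\]
Write $\varphi_s(y)=(q,p)$ and $\varphi_s(y')=(q',p')$. Then $|y-y'|\ge c|p-p'|$, and by the decay of $f_s$
\[
\iint\frac{f_s(q',p')\,\dd q'\,\dd p'}{|p-p'|\,(|q-q'|+r)^3}\le C\log N .
\]

c) The first bound follows from a). In the second, $|p-p'|\le Cd$, and $\int(|q|+r)^{-4}\dd q\le C/r$.
\end{proof}

\noindent We denote the Schatten norm of order four by $\|w\|_4=(\tr(w^*w)^2)^{1/4}$. Recall that $\|ww'\|_\HS\le\|w\|_4\|w'\|_4$.

\begin{Lemma}\label{Lemma:Gamma}
We have
\[
\|\Gamma_t\|_4\le C,\qquad \Bigl\|\Gamma_t+\int_0^t\bar h_s\,\dd s\Bigr\|_\HS\le C,\qquad \|\Gamma_t\|^2_\HS\le C\log N .
\]
The first and the last bound also hold for $g^a_t$, uniformly in $a$.
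\end{Lemma}

\begin{proof}
The convolution of $|q|^{-2}$ with itself is $C/|q|$. So the kernel of $h_t^*h_t$ is bounded by $C(1+|x(t)|^{-1})$, which is bounded in $L^2(\nu\otimes\nu)$. Thus $\|h_t\|_4\le C$. The first claim follows from \eqref{Gammadot} by Gronwall's lemma. The second follows by integrating \eqref{Gammadot}, and the third from the second and Lemma \ref{Lemma:enc}~b). For $g^a_t$ use \eqref{spectrum}.
\end{proof}

\section{Laws of large numbers}
In this section $y_1,\dots,y_N$ are independent with law $\nu$.

\subsection{Sums over groups of particles}
For a function $w$ of $l$ variables let
\[
U(w)=N^{-l/2}\sum_{i_1,\dots,i_l\text{ distinct}}w(y_{i_1},\dots,y_{i_l}),\qquad
\|w\|_*=\max_{\emptyset\ne I\subset\{1,\dots,l\}}N^{(1-|I|)/2}\sup_{y_I}\|w(y_I,\cdot)\|_{L^2}.
\]
The $L^2$ norm is taken with respect to $\nu$ in all variables outside $I$. For $l=0$ we put $U(w)=w$ and $\|w\|_*=|w|$. The norm is monotone in $|w|$, and $\|w\|_{L^2}\le\|w\|_*$. The number $l$ will always be bounded independently of $N$.

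\begin{Lemma}\label{Lemma:moments}
If $w$ is canonical, then $U(w)\prec\|w\|_{L^2}+N^{-1/2}\|w\|_*$.
\end{Lemma}

\begin{proof}
We use the Rosenthal inequality for canonical $U$-statistics (\cite[Section 2]{GLZ}, together with the decoupling theorem \cite[Theorem 3.1.1]{dlPG}). It states that for $M\ge2$
\[
\IE|U(w)|^M\le C_{l,M}\sum_{I\subset\{1,\dots,l\}}N^{|I|(1-M/2)}\int\|w(y_I,\cdot)\|_{L^2}^M\,\nu^{\otimes I}(\dd y_I).
\]
Hence $\|U(w)\|_{L^M}\le C(\|w\|_{L^2}+N^{l/M-1/2}\|w\|_*)$, and $M$ may be taken arbitrarily large.
\end{proof}

\begin{Lemma}\label{Lemma:ops}
Let $A\ge0$ be symmetric, let $w$ be a function of $l\ge1$ variables, and let $i\ne j$ be indices in $\{1,\dots,l\}$. Then
\begin{enumerate}[(i)]
\item $\|A(y_i,y_{l+1})\,w\|_*\le([A]_2+N^{-1/2}[A]_\infty)\|w\|_*$;
\item $\|A(y_i,y_j)\,w\|_*\le[A]_\infty\|w\|_*$;
\item $\|\int A(y_i,y_j)\,w\,\nu(\dd y_j)\|_*\le[A]_2\|w\|_*$;
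\item the integral operator $A$, acting in the $i$-th variable, has norm at most $[A]_1$ for $\|\cdot\|_*$;
\item $\|A(y_i,y_{l+1})\,w\|_{L^2}\le[A]_2\|w\|_*$ and $\|A(y_i,y_j)\,w\|_{L^2}\le N^{1/2}[A]_2\|w\|_*$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) If $l+1\notin I$, integrate over $y_{l+1}$ first. If $I=\{l+1\}$, integrate $|w|^2$ over all variables except $y_i$, which gives at most $\|w\|_*^2$, and then integrate over $y_i$. If $I$ contains $l+1$ and another index, bound $A$ by its supremum.

(ii) is immediate, and (iii) is the Cauchy--Schwarz inequality in $y_j$.

(iv) is Minkowski's inequality if $i\in I$ and Schur's test if $i\notin I$.

(v) In the first bound integrate over $y_{l+1}$ first. In the second, integrate over all variables except $y_i,y_j$ first, and use the term $I=\{i,j\}$ of $\|w\|_*$.
\end{proof}

\noindent Let $\mathsf P_i$ denote integration of the $i$-th variable against $\nu$, and let $\mathsf P_i'=1-\mathsf P_i$. By (iv) with $A=1$, both are bounded for $\|\cdot\|_*$. Discarding a variable on which a function does not depend does not increase its norm.

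\subsection{Successive sampling}
Let $1\le n\le N$ and $a=n/N$. Let $w$ be a symmetric canonical function of two variables with
\begin{equation}\label{wcond}
\|w\|_*\prec1,\qquad \|w\|\le C,\qquad aw\le1-c .
\end{equation}
For $m\le n$ define
\[
w_m=w\Bigl(1-\frac{n-m}Nw\Bigr)^{-1},\qquad u_m=\frac1N\sum_{i<m}w_m(\cdot,y_i),\qquad
G[w]=\prod_{m=1}^n\frac{e^{u_m(y_m)}}{\int e^{u_m}\dd\nu}.
\]
Integrating over $y_n,y_{n-1},\dots$ shows that $G[w]$ is a probability density with respect to $\nu^{\otimes n}$.

\begin{Proposition}\label{Prop:sampling}
Under \eqref{wcond} we have $\|w_m\|_*\prec1$, $|\log G[w]|\le CN^2$, and
\[
\log G[w]=\frac1N\sum_{i<j\le n}w(y_i,y_j)+\frac12\log\dettwo(1-aw)+O_\prec(N^{-1/2}).
\]
\end{Proposition}

\begin{proof}
All products of kernels in this proof are operator products. For $0\le\tau\le a$ the operators $(1-\tau w)^{-1}$ are uniformly bounded. For a bounded operator $X$, the kernel of $wXw$ is $\langle w(y,\cdot),Xw(y',\cdot)\rangle$, so its supremum is at most $\|X\|\,\|w\|_*^2$. This applies to $w_m-w$ and to products of two or three of the $w_m$. Their kernels are therefore canonical with supremum $\prec1$. In particular $\|w_m\|_*\prec1$ and $\sup|u_m|\prec N^{1/2}$, which gives the first two claims.

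Fix $y$ and $\epsilon>0$. Then $u_m(y)$ is a sum of independent centered variables, each bounded by $N^{-1/2+\epsilon}$, with total variance at most $N^{-1+2\epsilon}$. Hence $\IE\exp(N^{1/2-\epsilon}|u_m(y)|)\le C$. By Minkowski's inequality,
\[
\|u_m\|_{L^2}^2\prec N^{-1},\qquad \int|u_m|^3e^{|u_m|}\dd\nu\prec N^{-3/2}.
\]
Since $\int u_m\,\dd\nu=0$, Taylor's formula gives
\begin{equation}\label{logG}
\log G[w]=\sum_{m\le n}u_m(y_m)-\frac12\sum_{m\le n}\|u_m\|_{L^2}^2+O_\prec(N^{-1/2}).
\end{equation}
Next, $\|u_m\|_{L^2}^2=N^{-2}\sum_{i,j<m}w_m^2(y_i,y_j)$. The terms with $i=j$ are independent with mean $\tr w_m^2$. By Hoeffding's inequality,
\begin{equation}\label{bracket}
\sum_{m\le n}\|u_m\|_{L^2}^2=\frac2{N^2}\sum_{i<j<m\le n}w_m^2(y_i,y_j)+\frac1{N^2}\sum_{m\le n}(m-1)\tr w_m^2+O_\prec(N^{-1/2}).
\end{equation}
The second term is a Riemann sum. Up to $O(\|w\|_\HS^2/N)$ it equals
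\[
\int_0^as\,\tr\bigl[w^2(1-(a-s)w)^{-2}\bigr]\dd s=-\log\dettwo(1-aw),
\]
as one checks eigenvalue by eigenvalue.

After inserting \eqref{bracket} into \eqref{logG}, the pair $i<j$ carries the kernel $\frac1N(w_j-\frac1N\sum_{m>j}w_m^2)$. From $w_n=w$ and $w_{m-1}-w_m=\frac1Nw_{m-1}w_m$ we get
\[
w_j-\frac1N\sum_{j<m\le n}w_m^2=w+e_j,\qquad e_j=\frac1{N^2}\sum_{j<m\le n}w_{m-1}w_m^2 .
\]
The kernel $e_j$ is canonical and $\sup|e_j|\prec N^{-1}$. Hoeffding's inequality, conditionally on $y_j$, gives $\sum_{i<j}e_j(y_i,y_j)\prec N^{-1/2}$. Summing over $j$ and dividing by $N$ completes the proof.
\end{proof}

\section{Construction of the correctors}
Let $\mathcal L_t=\sum_i\dot y_i\cdot\nabla_{y_i}$ be the generator of \eqref{ydot}. A \emph{family} is a finite collection of canonical functions with different numbers of variables. We extend $U$ to families by linearity, and norms of families are sums over the members.

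\subsection{The action of the generator}
Let $w$ be a smooth canonical function of $l$ variables, and put
\[
w_{ij}=B_t(y_i,y_j)\cdot\nabla_iw\quad(i\le l,\ j\le l+1,\ j\ne i),\qquad w_{i0}=b_t(y_i)\cdot\nabla_iw .
\]
The particle exerting the force is either one of the $l$ particles or a new one. Hence
\begin{equation}\label{LU}
\mathcal L_tU(w)=N^{-1/2}\sum_{i\le l}U(w_{i,l+1})+N^{-1}\sum_{i\ne j\le l}U(w_{ij})+\sum_{i\le l}U(w_{i0}).
\end{equation}
The functions $w_{i,l+1}$ and $w_{i0}$ can fail to be canonical only in $y_i$. For $j\le l$, the function $w_{ij}$ can fail only in $y_i$ and $y_j$. We insert $1=\mathsf P+\mathsf P'$ in these variables. If a function of $l'$ variables does not depend on one of them, discarding that variable produces a factor $(N-l'+1)/\sqrt N$ in front of $U$.

Choose a smooth function $\chi(y,y')$ with values in $[0,1]$ which equals $1$ for $|y-y'|\le d$, vanishes for $|y-y'|\ge2d$, and satisfies $|\partial^\alpha\chi|\le C_\alpha d^{-|\alpha|}$. Write $\chi_{ij}=\chi(y_i,y_j)$. Then \eqref{LU} becomes the exact identity
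\begin{equation}\label{split}
\mathcal L_tU(w)=U(\mathsf Lw)+U(\mathsf Fw)+U(\mathsf Rw),
\end{equation}
with the following three families. All sums run over $i,j\le l$ with $i\ne j$.
\begin{align*}
\mathsf Lw={}&\sum_i\mathsf P_iw_{i,l+1}+\sum_{i,j}\mathsf P_i\mathsf P_jw_{ij},\\[1ex]
\mathsf Fw={}&\frac1{\sqrt N}\sum_i\mathsf P_i'\mathsf P_{l+1}'\bigl[(1-\chi_{i,l+1})w_{i,l+1}\bigr]+\frac1N\sum_{i,j}\mathsf P_i'\mathsf P_j'\bigl[(1-\chi_{ij})w_{ij}\bigr]\\
&+\frac{N-l+1}{N^{3/2}}\sum_{i,j}(\mathsf P_i'\mathsf P_j+\mathsf P_i\mathsf P_j')w_{ij}\\
&-\frac lN\sum_i\mathsf P_iw_{i,l+1}+\Bigl(\frac{(N-l+1)(N-l+2)}{N^2}-1\Bigr)\sum_{i,j}\mathsf P_i\mathsf P_jw_{ij},\\[1ex]
\mathsf Rw={}&\frac1{\sqrt N}\sum_i\mathsf P_i'\mathsf P_{l+1}'\bigl[\chi_{i,l+1}w_{i,l+1}\bigr]+\frac1N\sum_{i,j}\mathsf P_i'\mathsf P_j'\bigl[\chi_{ij}w_{ij}\bigr]\\
&+\sum_i\mathsf P_i'w_{i0}+\frac{N-l+1}{\sqrt N}\sum_i\mathsf P_iw_{i0}.
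\end{align*}
Integrated variables are discarded. In $\mathsf P_iw_{i,l+1}$, the variable $y_{l+1}$ takes the place of $y_i$.

By \eqref{ibp}, the operator $\mathsf L$ contains no derivatives:
\begin{equation}\label{Lform}
\mathsf Lw=-\sum_i(h_t^*)_iw-\sum_{i,j}\mathsf P_i\mathsf P_j\bigl[h_t(y_i,y_j)w\bigr],
\end{equation}
where $(h_t^*)_i$ acts in the $i$-th variable. It is the collective response and will be treated exactly. The part $\mathsf F$ is small after integration in time. The part $\mathsf R$ contains the slow pairs and is small at each fixed time.

\subsection{Estimates}
For $K\ge0$ define the pointwise quantity $|w|_K=\sum_{|\alpha|\le K}r^{|\alpha|}|\partial^\alpha w|$.

\begin{Definition}
A time-dependent family $w$ has \emph{size} $\zeta$, respectively \emph{integrated size} $\zeta$, if for every $K$
\[
\Bigl\|\sup_{t\le T}|w_t|_K\Bigr\|_*\prec\zeta,\qquad\text{respectively}\qquad\Bigl\|\int_0^T|w_t|_K\,\dd t\Bigr\|_*\prec\zeta .
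\]
\end{Definition}

\noindent The supremum and the integral stand inside the norm. This lets us use $\bar A$, whose $L^2$ norm is logarithmic, in place of $A_t$, whose $L^2$ norm is of order $r^{-1/2}$.

\begin{Lemma}\label{Lemma:sizes}\mbox{}
\begin{enumerate}[a)]
\item $\bar h$ has integrated size $1$.
\item If $v$ has integrated size $\zeta$, the solution of $\partial_tw+\mathsf Lw=v$, $w_0=0$, has size $\zeta$.
\item If $w$ has size $\zeta$, then $\mathsf Fw$ has integrated size $N^{-2\eta}\zeta$ and size $N\zeta$.
\item If $w$ has size $\zeta$, then $U(\mathsf Rw_t)\prec N^{-2\eta}\zeta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
a) Let $S_t=(\nabla_p\log f_t)\circ\varphi_t$, which is bounded with all derivatives. Since $k^N$ is odd,
\begin{equation}\label{hbar}
\bar h_t(y,y')=\bigl(S_t(y)-S_t(y')\bigr)\cdot k^N(x(t))-S_t(y)\cdot E^N_t(Q_t(y))-S_t(y')\cdot E^N_t(Q_t(y')).
\end{equation}
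Thus $|\bar h_t|_K\le C+C(\min\{1,|y-y'|\}+r)A_t$. By Lemma \ref{Lemma:enc}~a) and $A_t\le Cr^{-2}$, the time integral is at most $C/r\le C\sqrt N$. This controls the term $I=\{1,2\}$ of the norm. The terms with $|I|=1$ are bounded by $C[\bar A]_2\prec1$.

b) The first sum in \eqref{Lform} preserves the number of variables, and the second lowers it by two. We therefore solve by descending induction on this number. For the top member, put $v^\sharp=\int_0^T|v_t|_K\,\dd t$, and let $\mathsf A_t=\sum_i(A_t)_i$ be the sum of the integral operators $A_t$ acting in the single variables. In $(h_t^*)_iw$, derivatives with respect to $y_i$ fall on $h_t$. By \eqref{Bbounds}, the Picard series gives the pointwise bound
\[
\sup_{t\le T}|w_t|_K\le\sum_{j\ge0}C^j\int_{0<t_1<\dots<t_j<T}\mathsf A_{t_j}\cdots\mathsf A_{t_1}v^\sharp\,\dd t_1\cdots\dd t_j .
\]
By Lemma \ref{Lemma:ops}~(iv) and $[A_t]_1\le C$, the right side has norm at most $e^{CT}\|v^\sharp\|_*$. The source produced by the second sum in \eqref{Lform} satisfies
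\[
\int_0^T\bigl|\mathsf P_i\mathsf P_j[h_t(y_i,y_j)w_t]\bigr|_K\,\dd t\le C\,\mathsf P_i\mathsf P_j\Bigl[\bar A(y_i,y_j)\sup_t|w_t|_K\Bigr].
\]
It has integrated size $\zeta$ by Lemma \ref{Lemma:ops}~(iii), and the induction continues.

c) Let $w^*=\sup_t|w_t|_{K+1}$. By \eqref{Bbounds} and $r\le d$,
\[
|w_{ij}|_K\le\frac CrA_t(y_i,y_j)\,w^*,\qquad
|(1-\chi_{ij})w_{ij}|_K\le\frac CrA_t(y_i,y_j)\one_{|y_i-y_j|\ge d}\,w^* .
\]
Integration in time replaces $A_t$ by $\bar A$. The projections are harmless, since $|\mathsf P_iv|_K\le\mathsf P_i|v|_K$. By Lemma \ref{Lemma:enc} and parts (i), (ii), (iii) of Lemma \ref{Lemma:ops}, the first three sums in $\mathsf Fw$ have the integrated sizes
\[
\frac1{\sqrt N\,r}\Bigl(1+\frac1{\sqrt N\,rd}\Bigr)\zeta=\Bigl(\theta+\frac{\theta^2}d\Bigr)\zeta,\qquad
\frac1{Nr}\cdot\frac1{rd}\,\zeta=\frac{\theta^2}d\,\zeta,\qquad \theta\zeta .
\]
The last two sums have coefficients $O(1/N)$ and, by \eqref{Lform}, integrated size $\zeta/N$. Now use \eqref{eta}. For the size, all coefficients are $O(N^{-1/2})$, and we bound $A_t$ by $Cr^{-2}\le CN$.

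d) Let $\omega=[A_t\one_{|y-y'|\le2d}]_2\le Cd^{3/2}r^{-1/2}$. By Lemma \ref{Lemma:ops}~(v), the first two sums in $\mathsf Rw_t$ have $L^2$ norm $\prec\theta\omega\zeta$. By (i), (ii) and $A_t\le Cr^{-2}$, they satisfy
\[
N^{-1/2}\|\cdot\|_*\prec\bigl(\theta\omega+N^{-3/2}r^{-3}\bigr)\zeta=(\theta\omega+\theta^3)\zeta .
\]
By \eqref{Bbounds}, the third sum has size $r\zeta$. In the fourth, $\mathsf P_iw_{i0}=-\mathsf P_i[\beta_t(y_i)w]$ by \eqref{ibp}, so this sum has size $\sqrt N\,r^2\zeta$. The claim follows from Lemma \ref{Lemma:moments} and \eqref{eta}.
\end{proof}

\begin{Proposition}\label{Prop:corr}
We have $\|g_t\|_*\prec1$. There are functions $\Lambda_t'\prec N^{-2\eta}$ and $\mathcal R_t\prec N^{-2\eta}$ such that along every trajectory
\begin{equation}\label{rep}
\ell_t(Y(t))=\Lambda_t(Y(t))+\Lambda_t'(Y(t))-\int_0^t\mathcal R_s(Y(s))\,\dd s .
\end{equation}
\end{Proposition}

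\begin{proof}
Define families $w^{(m)}$, vanishing at $t=0$, by
\[
(\partial_t+\mathsf L)w^{(0)}=-\tfrac12\bar h,\qquad(\partial_t+\mathsf L)w^{(m+1)}=-\mathsf Fw^{(m)} .
\]
The members of $w^{(m)}$ have at most $m+2$ variables. By Lemma \ref{Lemma:sizes}, $w^{(m)}$ has size $N^{-2m\eta}$. Fix $m_0$ with $2m_0\eta\ge2$ and let $w=\sum_{m\le m_0}w^{(m)}$. By \eqref{split},
\[
(\partial_t+\mathcal L_t)U(w)=-\tfrac12U(\bar h)+U(\mathsf Fw^{(m_0)})+U(\mathsf Rw).
\]
Comparing with \eqref{elldot}, we obtain \eqref{rep} with $U(w^{(0)})$ in place of $\Lambda$ and
\[
\Lambda'=U(w-w^{(0)}),\qquad\mathcal R=U(\mathsf Fw^{(m_0)})+U(\mathsf Rw)+\sqrt N\,U(\beta).
\]
Both are $\prec N^{-2\eta}$, by Lemmas \ref{Lemma:moments} and \ref{Lemma:sizes} together with \eqref{Bbounds} and \eqref{eta}.

It remains to identify $w^{(0)}$. Since $1-g=(VV^*)^{-1}$,
\begin{equation}\label{gdot}
-\dot g=h^*(1-g)+(1-g)h .
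\end{equation}
By \eqref{Lform}, this says that $\frac12g$ solves the equation for the two-variable member of $w^{(0)}$. The two therefore agree, and $g$ has size $1$. The only other member is a constant, whose time derivative is $\tr(gh)$. On the other hand, \eqref{gdot} and $\Gamma(1-g)=g$ give
\[
\frac{\dd}{\dd t}\log\dettwo(1-g)=-\tr(\Gamma\dot g)=2\tr(gh).
\]
Hence $U(w^{(0)})=\Lambda$.
\end{proof}

\section{Proof of Theorems \ref{Thm:law} and \ref{Thm:entropy}}
By \eqref{spectrum} and Proposition \ref{Prop:corr}, $w=g_t$ satisfies \eqref{wcond} with $n=N$. For this choice $w_m=g_t^{m/N}$. So $G[g_t]$ is the density of $G^N_t$ in characteristic coordinates, and $\|g_t^{m/N}\|_*\prec1$.

Now let $n\le N$ and $a=n/N$. We have $1-ag^a_t=(1+a\Gamma_t)^{-1}\ge c$. Hence there is a constant $c_1>0$ such that $w=\lambda g^a_t$ satisfies \eqref{wcond} whenever $|\lambda-1|\le c_1$. For $\lambda=1$ we again find $w_m=g_t^{m/N}$. Thus $G[g^a_t]$ is the density of the first $n$ particles under $G^N_t$.

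\begin{proof}[\textbf{Proof of Theorem \ref{Thm:law}}]
1) \emph{A tail bound for independent particles.} Let $\lambda=1+c_1$. By Lemma \ref{Lemma:Gamma}, $\log\dettwo(1-g_t)$ and $\log\dettwo(1-\lambda g_t)$ are $O(\log N)$. By Propositions \ref{Prop:sampling} and \ref{Prop:corr}, there is a constant $C_0$ such that
\[
\lambda(\Lambda_t+\Lambda_t')\le\log G[\lambda g_t]+C_0\log N
\]
outside a $\nu^{\otimes N}$-negligible set $\mathcal N_t$. Since $G[\lambda g_t]$ has integral one, Markov's inequality gives
\begin{equation}\label{tail}
\nu^{\otimes N}\bigl[\Lambda_t+\Lambda_t'\ge\xi\bigr]\le N^{C_0}e^{-\lambda\xi}+\nu^{\otimes N}(\mathcal N_t)\qquad\text{for all }\xi .
\end{equation}

2) \emph{The stopped system.} Given $D$, choose $L$ with $c_1L\ge D+C_0+3$. Let $\tau$ be the first time in $[0,T]$ at which $\ell_t(Y(t))=L\log N$, and $\tau=\infty$ if there is none. The law of $Y(t)$ is $e^{\ell_t}\nu^{\otimes N}$, and $\ell_t(Y(t))\le L\log N$ on $\{t\le\tau\}$. Therefore
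\begin{equation}\label{stopped}
\IP_0\bigl[t\le\tau,\ Y(t)\in\mathcal B\bigr]\le N^L\,\nu^{\otimes N}(\mathcal B)
\end{equation}
for every Borel set $\mathcal B$. With Jensen's inequality in time, we get for every $M\ge1$
\[
\IE_0\Bigl(\int_0^{\tau\wedge T}|\mathcal R_s(Y(s))|\,\dd s\Bigr)^M\le T^MN^L\sup_s\int|\mathcal R_s|^M\dd\nu^{\otimes N}\le C_MN^{L-3\eta M/2}.
\]
So outside a $\IP_0$-negligible event $\mathcal E$,
\begin{equation}\label{Rsmall}
\int_0^{\tau\wedge T}|\mathcal R_s(Y(s))|\,\dd s\le N^{-\eta}.
\end{equation}

3) \emph{The threshold is not reached.} Suppose that $\tau\le T$ and that $\mathcal E$ does not occur. Let $t$ be the largest multiple of $N^{-3}$ with $t\le\tau$. The right side of \eqref{elldot} is $O(N^2)$, so $\ell_t(Y(t))\ge L\log N-1$. By \eqref{rep} and \eqref{Rsmall},
\[
(\Lambda_t+\Lambda_t')(Y(t))\ge L\log N-2 .
\]
Summing \eqref{stopped} over the grid and using \eqref{tail}, we find
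\begin{equation}\label{tau}
\IP_0[\tau\le T]\le\IP_0(\mathcal E)+CN^{3+L}\Bigl(N^{C_0-\lambda L}+\sup_t\nu^{\otimes N}(\mathcal N_t)\Bigr)\le C_DN^{-D}.
\end{equation}

4) \emph{Conclusion.} Part a) follows from \eqref{stopped} and \eqref{tau}. Since $D$ is arbitrary, every family of events that is negligible under $\nu^{\otimes N}$ is negligible under the law of $Y(t)$. This applies to $\{|\Lambda_t'|>N^{-\eta}\}$. By Proposition \ref{Prop:sampling} it also applies to $\{|\log G[g_t]-\Lambda_t|>N^{-\eta}\}$. With \eqref{rep} and \eqref{Rsmall} we conclude that, outside an event of probability $O(N^{-D})$,
\[
|\ell_t-\Lambda_t|\le2N^{-\eta},\qquad|\ell_t-\log G[g_t]|\le3N^{-\eta}\qquad\text{at }Y(t).
\]
The first inequality gives b). The difference in the second is always $O(N^2)$. Taking $D=3$, we obtain
\begin{equation}\label{HFG}
H(F^N_t|G^N_t)=\IE_0\bigl[(\ell_t-\log G[g_t])(Y(t))\bigr]\le CN^{-\eta}.
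\end{equation}
This completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{Thm:entropy}}]
Let $a=n/N$. For $|\lambda-1|\le c_1$ put
\[
X=\frac1N\,\IE_0\sum_{i<j\le n}g^a_t(y_i(t),y_j(t)),\qquad\psi(\lambda)=-\frac12\log\dettwo(1-\lambda ag^a_t).
\]
Let $\mathcal H(\lambda)\ge0$ be the relative entropy of the law of $(y_1(t),\dots,y_n(t))$ with respect to $G[\lambda g^a_t]\,\nu^{\otimes n}$. The error term in Proposition \ref{Prop:sampling} is always $O(N^2)$. By Theorem \ref{Thm:law}~a), at $Y(t)$ it exceeds $N^{-\eta}$ only on a negligible event. Hence
\[
\mathcal H(\lambda)=H_n(t)-\lambda X+\psi(\lambda)+O(N^{-\eta}).
\]
Relative entropy decreases when we pass to marginals, so $\mathcal H(1)\le CN^{-\eta}$ by \eqref{HFG}. It follows that
\[
(\lambda-1)X\le\psi(\lambda)-\psi(1)+CN^{-\eta}.
\]
By Lemma \ref{Lemma:Gamma}, $|\psi''|\le C\log N$. Choosing $\lambda=1\pm N^{-\eta/2}$ gives $X=\psi'(1)+O(N^{-\kappa})$, and thus
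\[
H_n(t)=\psi'(1)-\psi(1)+O(N^{-\kappa}).
\]
From $1-ag^a_t=(1+a\Gamma_t)^{-1}$ we compute
\[
\psi'(1)=\tfrac12\tr[a\Gamma_t-ag^a_t],\qquad\psi(1)=\tfrac12\tr[\log(1+a\Gamma_t)-ag^a_t].
\]
This is the stated formula. By \eqref{spectrum} and Lemma \ref{Lemma:Gamma}, the trace is at most $Ca^2\|\Gamma_t\|_\HS^2\le Ca^2\log N$. The last assertion follows from Pinsker's inequality.
\end{proof}

\section{The Coulomb logarithm}
In this section $t>0$ is fixed, and there is no perfect focus on $[0,t]$. We first show that two characteristics which meet almost never meet again.

\begin{Lemma}\label{Lemma:once}
Fix $s\in[0,t]$ and $q$. For almost every $(p,p')$, we have $Q_{s',s}(q,p)\ne Q_{s',s}(q,p')$ for all $s'\in[0,t]\setminus\{s\}$.
\end{Lemma}

\begin{proof}
Let $X(s')=D_pQ_{s',s}(q,p)$, and call $s'$ conjugate for $p$ if $X(s')$ is singular. We recall the classical fact that there are finitely many such times. The matrix $X$ solves $\ddot X=(\nabla E)X$ with $X(s)=0$ and $\dot X(s)=1$. As $\nabla E$ is symmetric, so is $X^\top\dot X$. Suppose that $X(s_j)e_j=0$ with unit vectors $e_j\to e$ and times $s_j\to s_*$, $s_j\ne s_*$. Then $X(s_*)e=0$ and
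\[
0=X(s_*)e_j+(s_j-s_*)\dot X(s_*)e_j+o(|s_j-s_*|).
\]
Take the scalar product with $\dot X(s_*)e$. The first term drops out by symmetry, and we obtain $\dot X(s_*)e=0$. So $Xe\equiv0$, which contradicts $\dot X(s)=1$.

Now consider the zeros of the $C^1$ map $(p,p',s')\mapsto Q_{s',s}(q,p)-Q_{s',s}(q,p')$. Where $s'$ is not conjugate for $p$, the map is a submersion. These zeros lie on a four-dimensional manifold, whose projection to $(p,p')\in\IR^6$ is a null set. For the remaining zeros, fix $p$. There are finitely many conjugate times $s'\ne s$. For each of them, the admissible $p'$ form a null set because there is no perfect focus. Fubini's theorem completes the proof.
\end{proof}

\begin{Proposition}\label{Prop:log}
$\|\Gamma_t\|_\HS^2=(4\Sigma_t+o(1))\log N$.
\end{Proposition}

\begin{proof}
Let $\xi(s)=S_s(y)-S_s(y')$. By Lemma \ref{Lemma:Gamma} and \eqref{hbar}, it suffices to prove the asymptotics for
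\begin{align*}
I_N&=\iint\Bigl(\int_0^t\xi(s)\cdot k^N(x(s))\,\dd s\Bigr)^2\dd\nu\,\dd\nu\\
&=2\int_0^t\dd s\iint\xi(s)\cdot k^N(x(s))\Bigl(\int_0^t\xi(s')\cdot k^N(x(s'))\one_{|x(s')|\ge|x(s)|}\,\dd s'\Bigr)\dd\nu\,\dd\nu .
\end{align*}
In the indicator, equality is counted with weight $\frac12$. For fixed $s$ we use the variables
\[
\varphi_s(y)=(q,p),\qquad\varphi_s(y')=(q-Re,p'),\qquad R>0,\quad e\in S^2,
\]
and write $v=p-p'$. By Lemma \ref{Lemma:enc}~a), the inner integral is bounded by $C/((R+r)|v|)$. So the regions $R\le r$ and $R\ge1$ contribute $O(1)$. For $R\ge r$ we may replace $k^N$ by $k$ in both factors. Therefore
\[
I_N=2\int_r^1\mathcal I(R)\,\frac{\dd R}R+O(1),
\]
where $\mathcal I$ does not depend on $N$ and is given by
\begin{align*}
\mathcal I(R)&=\int_0^t\dd s\int\dd q\,\dd p\,\dd p'\int_{S^2}\dd e\ f_s(q,p)f_s(q-Re,p')\,\bigl(\xi(s)\cdot k(e)\bigr)\,\mathcal J_R,\\
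\mathcal J_R&=R\int_0^t\xi(s')\cdot k(x(s'))\one_{|x(s')|\ge R}\,\dd s',\qquad|\mathcal J_R|\le C/|v| .
\end{align*}

We compute the limit $R\to0$. Fix $0<s<t$, $q$, $e$ and a pair $p\ne p'$ as in Lemma \ref{Lemma:once}. Then
\[
x(s')=Re+(s'-s)v+O(|s'-s|^2).
\]
On a small fixed neighborhood of $s$ we have $|x(s')|\ge\frac12|v||s'-s|-R$. Outside this neighborhood $|x(s')|$ stays bounded below as $R\to0$, so that part of $\mathcal J_R$ is $O(R)$. Substitute $s'=s+R\tau$, and let $\xi_0=\nabla_p\log f_s(q,p)-\nabla_p\log f_s(q,p')$. Dominated convergence gives
\[
\mathcal J_R\longrightarrow\int_\IR\xi_0\cdot k(e+\tau v)\one_{|e+\tau v|\ge1}\,\dd\tau=\frac{2\sigma(1-|\mu|)}{|v|}\,\frac{\xi_0\cdot\Pi_ve}{|\Pi_ve|^2},\qquad\mu=\frac{e\cdot v}{|v|},
\]
for $|\mu|<1$. In polar coordinates around $v$,
\[
\int_{S^2}(\xi_0\cdot e)\,\frac{2(1-|\mu|)}{|v|}\,\frac{\xi_0\cdot\Pi_ve}{|\Pi_ve|^2}\,\dd e=\frac{2\pi|\Pi_v\xi_0|^2}{|v|}\int_{-1}^1(1-|\mu|)\,\dd\mu=\frac{2\pi|\Pi_v\xi_0|^2}{|v|}.
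\]
The integrand of $\mathcal I(R)$ is dominated by $Cf_s(q,p)(1+|p'|)^{-4}/|v|$, which is integrable. Hence $\mathcal I$ is bounded and $\mathcal I(R)\to2\int_0^t\mathcal D(f_s)\,\dd s$. Since $\log(1/r)=\delta\log N$, the claim follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{Thm:Landau}}]
It is classical that $\mathcal D$ vanishes on a smooth positive density only if that density is Maxwellian in $p$ for every $q$. This is impossible here, because $\nabla_p\log f_s$ is bounded. So $\Sigma_t>0$.

a) Let $a=n/N$. By Lemma \ref{Lemma:Gamma}, $\tr|\Gamma_t|^3\le\|\Gamma_t\|_\HS\|\Gamma_t\|_4^2\le C\sqrt{\log N}$. Expanding the logarithm in Theorem \ref{Thm:entropy}, which is allowed by \eqref{spectrum}, we get
\[
H_n(t)=\frac{a^2}4\|\Gamma_t\|_\HS^2+O\bigl(a^3\sqrt{\log N}+N^{-\kappa}\bigr).
\]
Now apply Proposition \ref{Prop:log}.

b) The entropy of $F^N_t$ is conserved and equals $N\mathcal S(f_0)$. Hence
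\[
H_N(t)=N\bigl(\mathcal S(F^{N,1}_t)-\mathcal S(f_0)\bigr)+NH_1(t).
\]
Relative entropy with respect to a product measure is superadditive, so $nH_1\le H_n$. Taking $n=\lceil N^{1-\kappa/2}\rceil$ in Theorem \ref{Thm:entropy} gives $NH_1(t)\le CN^{-\kappa/2}\log N$. The claim follows from a) with $n=N$.

c) The distance is nondecreasing in $n$, so it suffices to treat $0<\lambda<\infty$. Then $a\to0$. By Theorem \ref{Thm:law} and Pinsker's inequality,
\[
\TV(F^{N,n}_t,f_t^{\otimes n})=\int\bigl(1-G[g^a_t]\bigr)_+\dd\nu^{\otimes n}+o(1).
\]
We use \eqref{logG} and \eqref{bracket} with $w_m=g_t^{m/N}$, under $\nu^{\otimes n}$. For fixed $m$, the terms $w_m^2(y_i,y_j)$ with $i<j$ are orthogonal, and $\|w_m^2\|_\HS\le C$ by Lemma \ref{Lemma:Gamma}. So the first sum in \eqref{bracket} is $O(a^2)$ in $L^2$. In the second sum, $\tr w_m^2=(1+O(a))\|\Gamma_t\|_\HS^2$. By Proposition \ref{Prop:log},
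\[
\sum_{m\le n}\|u_m\|_{L^2}^2\longrightarrow\varsigma^2:=2\lambda^2\Sigma_t\qquad\text{in probability.}
\]
The variables $u_m(y_m)$ are martingale differences with conditional variances $\|u_m\|_{L^2}^2$, and $\sum_m\IE|u_m(y_m)|^3\prec N^{-1/2}$. By the martingale central limit theorem \cite[Corollary 3.1]{HH}, $\log G[g^a_t]$ converges in law to $\varsigma Z-\varsigma^2/2$, with $Z$ standard normal. The distance therefore tends to
\[
\IE\bigl(1-e^{\varsigma Z-\varsigma^2/2}\bigr)_+=\IP\bigl[|Z|\le\varsigma/2\bigr]=\erf\Bigl(\frac\lambda2\sqrt{\Sigma_t}\Bigr).\qedhere
\]
\end{proof}

\section{Smaller cut-offs, open questions}
The condition $\delta>\frac14$ makes the bias $E^N-E=O(r^2)$ smaller than the fluctuations of order $N^{-1/2}$. It allows us to compare directly with the unregularized equation \eqref{VP}.

The condition $\delta<\frac49$ comes from slow pairs. A passage at distance $r$ with relative speed $d$ changes a velocity by about $1/(Nrd)$. Our expansion requires this to be smaller than $r$, the scale on which the correctors vary. Slower pairs are estimated without time integration, so they must be rare enough. The last two quantities in \eqref{eta} express these requirements. We expect that an exact treatment of slow encounters would extend all results to $\delta<\frac12$.

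For $\delta>\frac12$ we expect Theorem \ref{Thm:law} to change its form. Typical particles then leave their characteristics by more than the cut-off, and the finest correlations can no longer be described by a function of two particles. The entropy asymptotics and the threshold $N/\sqrt{\log N}$ should persist. For point charges, the natural conjecture is Theorem \ref{Thm:Landau} with $\delta$ replaced by $1$, since large deflections occur at distance $1/N$. We do not know how to prove this, even on the time interval of \cite{HL1}.

\begin{thebibliography}{99}
\bibitem{BPS} A.~V. Bobylev, M.~Pulvirenti and C.~Saffirio. From particle systems to the Landau equation: a consistency result. \emph{Comm. Math. Phys.} 319, 2013.
\bibitem{BP} N.~Boers and P.~Pickl. On mean field limits for dynamical systems. \emph{J. Stat. Phys.} 164, 2016.
\bibitem{BH} W.~Braun and K.~Hepp. The Vlasov dynamics and its fluctuations in the $1/N$ limit of interacting classical particles. \emph{Comm. Math. Phys.} 56, 1977.
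\bibitem{BDJ} D.~Bresch, M.~Duerinckx and P.-E. Jabin. A duality method for mean-field limits with singular interactions. arXiv:2402.04695.
\bibitem{dlPG} V.~H. de la Pe\~na and E.~Gin\'e. \emph{Decoupling: From Dependence to Independence}. Springer, 1999.
\bibitem{Dob} R.~L. Dobrushin. Vlasov equations. \emph{Funct. Anal. Appl.} 13, 1979.
\bibitem{Due} M.~Duerinckx. On the size of chaos via Glauber calculus in the classical mean-field dynamics. \emph{Comm. Math. Phys.} 382, 2021.
\bibitem{DJ} M.~Duerinckx and P.-E. Jabin. A duality method for mean-field limits with singular interactions: the 2D Vlasov--Poisson equation and fluctuations. arXiv:2608.04104.
\bibitem{DSR} M.~Duerinckx and L.~Saint-Raymond. Lenard--Balescu correction to mean-field theory. \emph{Probab. Math. Phys.} 2, 2021.
\bibitem{FP} M.~Feistl-Held and P.~Pickl. On the mean-field limit for the Vlasov--Poisson system. arXiv:2504.01471.
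\bibitem{FG} N.~Fournier and A.~Guillin. On the rate of convergence in Wasserstein distance of the empirical measure. \emph{Probab. Theory Related Fields} 162, 2015.
\bibitem{GLZ} E.~Gin\'e, R.~Lata{\l}a and J.~Zinn. Exponential and moment inequalities for $U$-statistics. In \emph{High Dimensional Probability II}, Birkh\"auser, 2000.
\bibitem{Grass} P.~Gra{\ss}. Microscopic derivation of Vlasov equations with singular potentials. arXiv:2105.06509.
\bibitem{GMM} M.~Grillakis, M.~Machedon and D.~Margetis. Second-order corrections to mean field evolution of weakly interacting bosons I. \emph{Comm. Math. Phys.} 294, 2010.
\bibitem{HH} P.~Hall and C.~C. Heyde. \emph{Martingale Limit Theory and Its Application}. Academic Press, 1980.
\bibitem{HJ} M.~Hauray and P.-E. Jabin. Particle approximation of Vlasov equations with singular forces: propagation of chaos. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 48, 2015.
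\bibitem{HL1} Z.~He and Z.~Lin. The mean-field limit for the three-dimensional Coulomb system with independent initial data. arXiv:2612.42283.
\bibitem{HL2} Z.~He and Z.~Lin. The Newtonian mean-field limit with independent initial data. arXiv:2612.43694.
\bibitem{JW} P.-E. Jabin and Z.~Wang. Mean field limit and propagation of chaos for Vlasov systems with bounded forces. \emph{J. Funct. Anal.} 271, 2016.
\bibitem{Lacker} D.~Lacker. Hierarchies, entropy, and quantitative propagation of chaos for mean field diffusions. \emph{Probab. Math. Phys.} 4, 2023.
\bibitem{LP} D.~Lazarovici and P.~Pickl. A mean field limit for the Vlasov--Poisson system. \emph{Arch. Ration. Mech. Anal.} 225, 2017. arXiv:1502.04608.
\bibitem{LNS} M.~Lewin, P.~T. Nam and B.~Schlein. Fluctuations around Hartree states in the mean-field regime. \emph{Amer. J. Math.} 137, 2015.
\bibitem{LionsPerthame} P.-L. Lions and B.~Perthame. Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system. \emph{Invent. Math.} 105, 1991.
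\bibitem{Loeper} G.~Loeper. Uniqueness of the solution to the Vlasov--Poisson system with bounded density. \emph{J. Math. Pures Appl.} 86, 2006.
\bibitem{PSV} G.~Papanicolaou, D.~Stroock and S.~R.~S. Varadhan. Martingale approach to some limit theorems. In \emph{Duke Turbulence Conference}, Duke Univ. Math. Ser. III, 1977.
\bibitem{PPS} T.~Paul, M.~Pulvirenti and S.~Simonella. On the size of chaos in the mean field dynamics. \emph{Arch. Ration. Mech. Anal.} 231, 2019.
\bibitem{Szn} A.-S. Sznitman. Nonlinear reflecting diffusion process, and the propagation of chaos and fluctuations associated. \emph{J. Funct. Anal.} 56, 1984.
\bibitem{Yau} H.-T. Yau. Relative entropy and hydrodynamics of Ginzburg--Landau models. \emph{Lett. Math. Phys.} 22, 1991.
\end{thebibliography}
\end{document}
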